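\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\renewcommand{\thesubsection}{\thesection\alph{subsection}}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Mor}{\operatorname{Mor}}
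\newcommand{\Char}{\operatorname{char}}
\newcommand{\rad}{\mathrm{rad}}

\title{On Kummer points of algebraic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Norm varieties, algebraic cobordism, index of a variety, Kummer extensions, $C_1$-fields.
{\em Mathematics Subject Classification (2020):} 14G05, 14C25, 12G10}


\begin{document}

\begin{abstract}
Let $p$ be a prime number and let $F$ be a field of characteristic $0$ whose finite extensions all have $p$-power degree.
Let $K$ be obtained from $F$ by adjoining all $p$-power roots of all its elements.
If $F$ contains the $p$-power roots of unity, $K$ is the maximal abelian extension of $F$.
We prove that the index of any complete $K$-variety divides the Euler characteristic of any coherent sheaf on it.
In particular, rationally connected $K$-varieties have rational points, and $K$ is a $C_1$-field.
This is stronger than Bogomolov's conjecture that $K$ has cohomological dimension at most $1$.
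The main step shows that a smooth projective $F$-variety whose cobordism class is not divisible by $p$ has a point over a Kummer extension of degree bounded in terms of its dimension.
The proof iterates a cyclic variant of the construction of standard norm varieties.
It uses a computation with Lubin--Tate groups given in the Appendix.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be a prime number.
A field is \emph{$p$-special} if the degree of each of its finite extensions is a power of $p$.
The norm variety of a nontrivial symbol modulo $p$ (see \cite{SJ}, \cite{KM}) has no closed point of degree prime to $p$, and yet its class in the cobordism ring is not divisible by $p$.
This combination of properties is essential in the proof of the Bloch--Kato conjecture \cite{Vo}, and in the theorems of N.~Karpenko and A.~Merkurjev on rationality of cycles over function fields of norm varieties \cite{KM}.

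Over a $p$-special field, a norm variety acquires a rational point once a suitable $p$th root is adjoined.
We ask whether the condition on the cobordism class is by itself enough for a variety to be split by radicals.
Every nonempty variety over a $p$-special field of characteristic $0$ has a point over a tower of radical extensions, but the Galois group involved can be any finite $p$-group.
The question is whether all the roots can be extracted from elements of the base field.
The answer is positive (Theorem \ref{kummer} gives the statement over an arbitrary field of characteristic $0$):

\begin{thm}\label{intro1}
For every power $m$ of $p$ there is an integer $s$ with the following property.
Let $F$ be a $p$-special field of characteristic $0$, and let $V$ be a smooth projective $F$-variety of dimension $<(p-1)m/2$ whose cobordism class is not divisible by $p$.
Then $V$ has a point over
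$$
F\big(\mu_m,\ c_1^{1/m},\dots,c_s^{1/m}\big)
$$
for some $c_1,\dots,c_s\in F^\times$.
\end{thm}

The condition on the cobordism class holds, for instance, if $\chi(V,\cO_V)$ is prime to $p$.
The exponent $m$ has to grow with the dimension (Example \ref{exponent}).

Write $F^{\rad}$ for the \emph{radical closure} of $F$, the field generated by all $p$-power roots of all elements of $F$.
If $F$ is $p$-special of characteristic $\ne p$ and contains all $p$-power roots of unity, then $F^{\rad}$ is the maximal abelian extension of $F$.
The \emph{index} $\ind X$ of a nonempty variety $X$ is the greatest common divisor of the degrees of its closed points.
Theorem \ref{intro1} leads to a determination of the index over the radical closure (see Theorem \ref{index} and Corollary \ref{rc}):

\begin{thm}\label{intro2}
Let $F$ be a $p$-special field of characteristic $0$ and let $K=F^{\rad}$.
For any nonempty complete $K$-variety $X$, the index of $X$ is the greatest common divisor of the integers $\chi(X,\cF)$, where $\cF$ runs over the coherent sheaves on $X$.
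In particular, any smooth complete rationally connected $K$-variety has a rational point.
\end{thm}

H.~Esnault, M.~Levine and O.~Wittenberg \cite{ELW} proved the same equality over Henselian discretely valued fields with algebraically closed residue field of characteristic $0$.
Its consequences for the conjectures of Kato and Kuzumaki are developed in \cite{Wi}.
The proof in \cite{ELW} uses regular models over the valuation ring, and no valuation is available in our situation.

It follows from Theorem \ref{intro2} that $F^{\rad}$ is a $C_1$-field, and this consequence extends to any characteristic $\ne p$ (Corollary \ref{C1}).
So $F^{\rad}$ has cohomological dimension at most $1$.
For fields containing an algebraically closed subfield, the last statement is a conjecture of F.~Bogomolov \cite{Bo}: the commutator subgroup of a Sylow subgroup of the absolute Galois group is free (Corollary \ref{free}).
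Variants and special cases of the conjecture are treated in \cite{Po} and \cite{QW}.
Theorem \ref{intro2} is not a consequence of the bound on cohomological dimension, since there are $3$-special fields of cohomological dimension $1$ carrying smooth cubic surfaces without rational points \cite{CTM}.

Two further results are related to Theorem \ref{intro1}.
For Severi--Brauer varieties, the existence of Kummer splitting fields follows from the Merkurjev--Suslin theorem \cite{MS}, which we do not use.
For torsors under connected linear groups, the existence of abelian splitting fields is a problem going back to J.~Tits and studied in \cite{CGR}; Corollary \ref{torsors} settles it over $p$-special fields.

All our results are local at $p$.
We do not prove the corresponding statements for the maximal abelian extension of a field which is not $p$-special, nor the form of Bogomolov's conjecture which concerns maximal pro-$p$ quotients.

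Here is the idea of the proof.
A standard norm variety is obtained from the previous one by means of the $p$th symmetric power, and this step raises the height of the cobordism class by one.
We raise the height of an arbitrary variety $Y$ by means of the cyclic power $Y^{p^a}/\mu_{p^a}$, where $a$ has to be large if the dimension of $Y$ is large.
Each step introduces one new radical.
To prevent the radicals from becoming nested, we require the radicands of the earlier steps to take equal values at the $p^a$ points, as in the Borsuk--Ulam theorem.
Each step also leaves room to cut down the dimension.
After many steps one can lower $a$, and the process ends with a variety of dimension $0$.

The use of symmetric powers is due to M.~Rost (see \cite{SJ} and \cite[\S5]{KM}).
For $a=1$, our computation is close to the symmetric operations of A.~Vishik \cite{Vi}.
Localization in equivariant cobordism goes back to T.~tom~Dieck \cite{tD}; see \cite{Ha} for algebraic fixed point theorems of this kind.
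The link between power operations and quotients of formal groups is due to M.~Ando \cite{An}.
The principle that a cyclic group of any order shifts the height by just one is known in stable homotopy theory \cite{six}.

Section \ref{ideals} collects the facts on cobordism that we need.
The step raising the height is carried out in Section \ref{cyclic}, using the computation of Appendix \ref{LT}, and it is iterated in Section \ref{points}.
Section \ref{closure} deals with the radical closure.

\medskip
The notation is as follows.
Unless stated otherwise, $F$ is a field of characteristic $0$, not necessarily $p$-special.
A \emph{variety} is a separated scheme of finite type over a field.
We write $\Omega_*$ for the algebraic cobordism of M.~Levine and F.~Morel \cite{LM}, and $\Omega^*$ for the same theory on smooth varieties, graded by codimension.
The ring $\Omega_*(\Spec F)$ is the Lazard ring $\LL$, graded by dimension.
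For a formal group law $G$, we write $+_G$ for its addition and $[r]_G$ for the multiplication by $r$.
The subscript is omitted for the universal law.

\section{Cobordism ideals}\label{ideals}

Let $X$ be a quasi-projective variety.
The group $\Omega_*(X)$ is generated by the classes $[Z\to X]$ of projective morphisms with $Z$ smooth and connected.
An element of $\Omega_*(X)$ is \emph{supported} on a closed subvariety $X'$ if it comes from $\Omega_*(X')$.
By the localization sequence \cite[Theorem 3.2.7]{LM}, this means that it vanishes on $X\setminus X'$.
We also use the generalized degree formula \cite[Theorem 4.4.7]{LM}, in this form: if a projective resolution of singularities is chosen for each integral closed subvariety of $X$, then the classes of these resolutions generate the $\LL$-module $\Omega_*(X)$.

For projective $X$, we write $\deg\colon\Omega_*(X)\to\LL$ for the push-forward and $I(X)$ for its image, a homogeneous ideal of $\LL$.

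\begin{lemma}\label{basic}
{\rm (1)} The ideal $I(X)$ is generated by its homogeneous elements of degree $\leq\dim X$.
If $X$ is smooth and connected, $I(X)$ is generated by $[X]$ and by homogeneous elements of degree $<\dim X$.

{\rm (2)} If $Z\dashrightarrow X$ is a rational map of smooth projective connected varieties, then $I(Z)\subset I(X)$.
\end{lemma}

\begin{proof}
The first statement follows from the generalized degree formula.
For the second one, choose a birational morphism $\rho\colon Z'\to Z$, with $Z'$ smooth and projective, such that $Z'\to X$ is a morphism.
The element $\rho_*(1)-1$ is supported on a proper closed subset of $Z$.
It is therefore an $\LL$-linear combination of classes of positive codimension, and so it is nilpotent.
Thus $\rho_*(1)$ is invertible, $\rho_*$ is surjective by the projection formula, and $I(Z)=I(Z')\subset I(X)$.
\end{proof}

Let $v_i\in\LL$ be the coefficient of $x^{p^i}$ in $[p](x)$.
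It has degree $p^i-1$, and $v_0=p$.
The elements $v_1,v_2,\dots$ form a part of a system of polynomial generators of $\LL\otimes\Z_{(p)}$.
For $h\geq1$ we set
$$
I_h:=(p,v_1,\dots,v_{h-1})\subset\LL.
$$
Modulo $I_h$, the series $[p](x)$ starts with $v_hx^{p^h}$.
The ideal $I_h$ is stable under the Landweber--Novikov operations.
By a theorem of P.~Landweber \cite{La}, the elements of $\LL/I_h$ killed by all these operations of positive degree form the subring $\F_p[v_h]$.

\begin{dfn}
A smooth projective connected variety $Y$ is \emph{$h$-minimal} if $I(Y)\not\subset I_h$, while all homogeneous elements of $I(Y)$ of degree $<\dim Y$ belong to $I_h$.
\end{dfn}

By Lemma \ref{basic}(2), this is a birational property of $Y$.

\begin{lemma}\label{minimal}
Let $Y$ be $h$-minimal.

{\rm (1)} There are an integer $r\geq0$ and an integer $u$ prime to $p$ such that $\dim Y=r(p^h-1)$ and $[Y]\equiv uv_h^r\pmod{I_h}$.

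{\rm (2)} For any closed subvariety $D\ne Y$ we have $I(D)\subset I_h$.
\end{lemma}

\begin{proof}
By Lemma \ref{basic}(1), $[Y]\notin I_h$.
The value of a Landweber--Novikov operation on $[Y]$ is the push-forward of a polynomial in the Chern classes of the tangent bundle $T_Y$, so it lies in $I(Y)$.
For an operation of positive degree, this value has degree $<\dim Y$ and hence lies in $I_h$.
Now (1) follows from Landweber's theorem.
The ideal $I(D)\subset I(Y)$ is generated in degrees $\leq\dim D<\dim Y$, which gives (2).
\end{proof}

\section{Cyclic powers}\label{cyclic}

In this section we fix integers $h\geq1$ and $a\geq1$, and we set
$$
n:=p^a,\qquad q:=p^{h+1},\qquad M:=(p-1)q^a/p.
$$
We view $\mu_n$ as a finite \'etale group scheme over $F$; it need not be constant.

\subsection{The Borel construction}

For an integer $N\geq q^a$ and a quasi-projective variety $T$ with an action of $\mu_n$, we set
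$$
T_N:=\big(T\times(\A^{N+1}\setminus0)\big)/\mu_n\qquad\text{and}\qquad B_N:=(\A^{N+1}\setminus0)/\mu_n,
$$
where $\mu_n$ acts on $\A^{N+1}$ by scalars.
The projection $\pi\colon T_N\to B_N$ is smooth if $T$ is smooth, and projective if $T$ is projective.
The tautological character of $\mu_n$ defines a line bundle $\cL$ on $B_N$.
We write $t$ for its first Chern class, as well as for the corresponding operator on $\Omega_*(T_N)$.

The variety $B_N$ is the complement of the zero section in the line bundle $\cO(-n)$ over $\PP^N$.
The projective bundle formula, homotopy invariance and localization therefore give
\begin{equation}\label{BN}
\begin{aligned}
\Omega^*(B_N)&=\LL[t]/\big(t^{N+1},[n](t)\big),\\
\Omega_*(D\times B_N)&=\Omega_*(D)\otimes_\LL\Omega^*(B_N)
\end{aligned}
\end{equation}
for any quasi-projective variety $D$.

\begin{lemma}\label{cut}
Let $r$ be a divisor of $n$ such that the stabilizer of each geometric point of $T$ is contained in $\mu_r$.
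Then for any $x\in\Omega_*(T_N)$ and $j\geq0$, the element $([r](t))^jx$ is supported on $T'_N$ for an invariant closed subvariety $T'\subset T$ of dimension $\leq\dim T-j$.
In particular, it is $0$ if $j>\dim T$.
\end{lemma}

\begin{proof}
The group $\mu_n/\mu_r$ acts freely on $T/\mu_r$.
Hence the pull-back of $\cL^{\otimes r}$ to $T_N$ comes from a line bundle on $T/\mu_n$.
That line bundle is trivial on a dense open subset.
It follows that $[r](t)x=c_1(\cL^{\otimes r})x$ is supported on $T'_N$ for an invariant closed $T'$ of dimension $<\dim T$.
Chern class operators commute with push-forwards, so we conclude by induction on $j$.
\end{proof}

We set $\tau:=[n/p](t)$.
Every proper subgroup of $\mu_n$ is contained in $\mu_{n/p}$.
Applying Lemma \ref{cut} to the complement of the fixed locus $T^{\mu_n}$, we get

\begin{cor}\label{concentration}
For any $x\in\Omega_*(T_N)$, the element $\tau^{\dim T+1}x$ is supported on $T^{\mu_n}\times B_N$.
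\qed
\end{cor}

\subsection{The order of a class}

Let $G$ be the Lubin--Tate formal group law over the ring of Witt vectors $W=W(\F_q)$ with $[p]_G(x)=px+x^q$ (see Appendix \ref{LT}).
Its reduction $\bar G$ modulo $p$ satisfies $[n]_{\bar G}(t)=t^{q^a}$.
By \eqref{BN}, the law $\bar G$ yields a ring homomorphism
$$
\Omega^*(B_N)\to\F_q[t]/(t^{q^a}),
$$
and this homomorphism kills $I_{h+1}$.
The \emph{order} $\ord x$ of $x\in\Omega^*(B_N)$ is the least exponent of $t$ occurring in the image of $x$.
It is $\infty$ if the image is $0$.

\begin{lemma}\label{large}
Let $T$ be a projective variety with an action of $\mu_n$ such that $I(T^{\mu_n})\subset I_h$.
If $N$ is sufficiently large, then $\ord\pi_*(x)\geq M$ for all $x\in\Omega_*(T_N)$.
\end{lemma}

\begin{proof}
Put $b:=\dim T+1$.
By Corollary \ref{concentration} and \eqref{BN},
\begin{equation}\label{inIh}
\tau^b\pi_*(x)\in I_h\,\Omega^*(B_N).
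\end{equation}
Complete $v_1,v_2,\dots$ to a system of polynomial generators of $\LL\otimes\Z_{(p)}$.
Define a homomorphism $\LL\to\F_q[[u]]$ by sending $v_h$ to $u$, and each other generator to the value given by $\bar G$.
It kills $I_h$.
The corresponding formal group law $H$ specializes to $\bar G$ at $u=0$, and
$$
[p]_H(z)=z^{p^h}w_0(z),\qquad w_0(0)=u,\qquad w_0(z)|_{u=0}=z^{q-p^h}.
$$
Let us still write $\tau$ for $[n/p]_H(t)$, and set $w:=w_0(\tau)\in\F_q[[u,t]]$.
Then
$$
[n]_H(t)=\tau^{p^h}w,\qquad w|_{t=0}=u,\qquad w|_{u=0}=t^{q^{a-1}(q-p^h)}=t^M.
$$
The second equality shows that $R:=\F_q[[u,t]]/(w)$ is a discrete valuation ring with uniformizer $t$.
The element $\tau$ is nonzero in $R$.
Indeed, otherwise the relation $w_0(\tau)=0$ would give $u=0$ in $R$, and then $t^M=0$ in $R$.
Let $r$ be the valuation of $\tau$ in $R$; it does not depend on $N$.

Let $P\in\F_q[[u,t]]$ be the image of a polynomial representing $\pi_*(x)$.
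By \eqref{inIh}, $\tau^bP\in t^{N+1}R$.
If $N+1\geq br+M$, it follows that $P\in(w,t^M)$.
Setting $u=0$, we see that $P|_{u=0}$ is divisible by $t^M$.
\end{proof}

\subsection{The coincidence class}

The \emph{cyclic power} of a projective variety $Y$ is the projective variety
$$
C(Y):=\Mor(\mu_n,Y),
$$
that is, the Weil transfer of $Y\times\mu_n$ along $\mu_n\to\Spec F$.
Over a field containing the $n$th roots of unity it becomes $Y^n$.
The group $\mu_n$ acts on $C(Y)$ by translations, and the fixed locus is the variety $Y$ of constant maps.
If $Y$ is smooth, so is $C(Y)$, and the normal bundle of $Y\times B_N$ in $C(Y)_N$ is
\begin{equation}\label{normal}
\bigoplus_{j=1}^{n-1}T_Y\otimes\cL^{\otimes j}.
\end{equation}

Let $Y$ be smooth and projective, and let $f=(f_1,\dots,f_s)$ be a morphism from $Y$ to $\Pi:=(\PP^1)^s$, where $s\geq0$.
It induces an equivariant morphism $C(Y)\to C(\Pi)$.
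We write $C(Y,f)$ for the preimage of $\Pi\subset C(\Pi)$.
This is the variety of the maps $y\colon\mu_n\to Y$ such that $f\circ y$ is constant.
The \emph{coincidence class}
$$
\xi\in\Omega^*\big(C(Y)_N\big)
$$
is the pull-back of the class of the smooth closed subvariety $\Pi_N\subset C(\Pi)_N$.
It vanishes off $C(Y,f)_N$, so it is supported on $C(Y,f)_N$.

\begin{prop}\label{small}
Assume that $Y$ is $h$-minimal of dimension $d$ and that
\begin{equation}\label{hyp}
s+\frac{d}{p^{ah}}<\frac{p^h-1}{2}.
\end{equation}
If $N$ is sufficiently large, then $\ord\pi_*(\xi)<M/2$.
\end{prop}

\begin{proof}
We use the notation of Appendix \ref{LT}.
Thus $\varpi$ is a point of $G$ of order $n$, and $\cO=W[\varpi]$ is a discrete valuation ring with uniformizer $\varpi$, where $\val p=1$.
The series
$$
g(x)=\prod_{j=0}^{n-1}\big(x+_G[j]_G(\varpi)\big)=g_1x+g_2x^2+\cdots
$$
is a homomorphism from $G$ to a formal group law $G'$, classified by $\varphi'\colon\LL\to\cO$.
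Finally,
$$
\theta=\frac{(p-1)p^h}{q-1}=M\val\varpi<1\qquad\text{and}\qquad\kappa=\frac{\theta}{p^h-1}.
$$

\smallskip
\emph{Step 1: reduction to the fixed locus.}
We make $\cO$ an $\LL$-algebra by means of $G$ and set $A:=\Omega^*(Y)\otimes_\LL\cO$.
By \eqref{BN}, the substitution $t\mapsto\varpi$ defines ring homomorphisms
$$
\Omega^*(B_N)\to\cO/\varpi^{N+1}\qquad\text{and}\qquad\Omega^*(Y\times B_N)\to A/\varpi^{N+1},
$$
which transform the push-forward along $Y$ into the map induced by $\deg\colon A\to\cO$.

Let $i\colon Y\times B_N\hookrightarrow C(Y)_N$ be the embedding, let $x_1,\dots,x_d$ be the Chern roots of $T_Y$, and put $z_l:=c_1(f_l^*T_{\PP^1})$.
Note that $z_l^2=0$.
By \eqref{normal}, the top Chern class of the normal bundle of $i$ is mapped to the class of
$$
e:=\prod_{k=1}^d\frac{g(x_k)}{x_k}\in A.
$$
By the self-intersection formula and \eqref{normal} applied to $\Pi$, the element $i^*(\xi)$ is mapped to the class of
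$$
e_f:=\prod_{l=1}^s(g_1+g_2z_l)\in A.
$$
The elements $e$ and $e_f$ do not depend on $N$.
Since $e-g_1^d$ is nilpotent, there are $e'\in A$ and a nonzero $c\in\cO$ with $ee'=c$.
We set
$$
\Lambda:=c^{-1}\deg(e'e_f)=\deg(e_f/e)\in\cO[1/p].
$$

By Corollary \ref{concentration}, $\tau^{nd+1}\xi=i_*(\eta)$ for some $\eta\in\Omega^*(Y\times B_N)$.
Let $\bar\eta\in A$ represent the image of $\eta$, and put $\tau_0:=[n/p]_G(\varpi)\ne0$.
Let $P\in W[t]$ be the image of a polynomial representing $\pi_*(\xi)$.
Applying $i^*$ and $\pi_*$ to the relation defining $\eta$, we obtain
$$
\tau_0^{nd+1}e_f\equiv e\bar\eta\qquad\text{and}\qquad\tau_0^{nd+1}P(\varpi)\equiv\deg\bar\eta\pmod{\varpi^{N+1}}.
$$
We multiply the first congruence by $e'$, apply $\deg$, and compare with the second one.
This gives
\begin{equation}\label{approx}
c\,\tau_0^{nd+1}\big(P(\varpi)-\Lambda\big)\in\varpi^{N+1}\cO.
\end{equation}

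\smallskip
\emph{Step 2: computation of $\Lambda$.}
We recall the Riemann--Roch formula for a formal group law $H$ over a $\Q$-algebra with exponential $\exp_H$ (see \cite[\S4.1]{LM}).
To compute the push-forward to the point of an expression in cobordism Chern roots, one replaces each root by $\exp_H$ of the corresponding root in the Chow ring, multiplies by $\prod_k y_k/\exp_H(y_k)$, and takes the degree $\int_Y$ of the $0$-dimensional component.
Here $y_1,\dots,y_d$ are the Chern roots of $T_Y$ in the Chow ring.

Let $\zeta_l$ be the first Chern class of $f_l^*\cO(1)$ in the Chow ring.
We have $\zeta_l^2=0$, so that $z_l$ is to be replaced by $2\zeta_l$.
Since $g$ is a homomorphism, $g(\exp_G(y))=\exp_{G'}(g_1y)$.
The formula for $H=G$ therefore gives
$$
\Lambda=\int_Y\ \prod_{l=1}^s(g_1+2g_2\zeta_l)\ \prod_{k=1}^d\frac{y_k}{\exp_{G'}(g_1y_k)}.
$$
For $J\subset\{1,\dots,s\}$, we set
$$
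Y_J:=\deg\prod_{l\in J}c_1\big(f_l^*\cO(1)\big)\in I(Y).
$$
This element has degree $d-|J|$, and $Y_\emptyset=[Y]$.
The component of codimension $d-|J|$ of $\prod_k y_k/\exp_{G'}(g_1y_k)$ is $g_1^{-|J|}$ times the same component of $\prod_k y_k/\exp_{G'}(y_k)$.
Using the formula for $H=G'$, we conclude that
\begin{equation}\label{sum}
\Lambda=\sum_J g_1^{s-|J|}\,(2g_2/g_1)^{|J|}\,\varphi'(Y_J).
\end{equation}

\smallskip
\emph{Step 3: valuations.}
Condition \eqref{hyp} means that $\kappa(s+dp^{-ah})<\theta/2$.
If $J\ne\emptyset$, then $Y_J\in I_h$ because $Y$ is $h$-minimal.
By Proposition \ref{valuations}, the corresponding summand of \eqref{sum} has valuation at least $\theta-s\kappa>\theta/2$.

For $J=\emptyset$, we write $[Y]\equiv uv_h^r\pmod{I_h}$ as in Lemma \ref{minimal}.
By Proposition \ref{valuations},
$$
\val\varphi'(v_h^r)=r\theta p^{-ah}=\kappa dp^{-ah}<\theta,
$$
while the elements of $\varphi'(I_h)$ have valuation at least $\theta$.
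Hence $\val\varphi'([Y])=\kappa dp^{-ah}$.
The summand $g_1^s\varphi'([Y])$ thus has valuation at most $\kappa(s+dp^{-ah})<\theta/2$.

It follows that $\val\Lambda<\theta/2$.
By \eqref{approx}, for large $N$ we also have $\val P(\varpi)<\theta/2$.
On the other hand, $P$ is the sum of a multiple of $p$ and a multiple of $t^j$, where $j$ is the minimum of $\ord\pi_*(\xi)$ and $q^a$.
If we had $\ord\pi_*(\xi)\geq M/2$, we would get $\val P(\varpi)\geq\min\big(1,(M/2)\val\varpi\big)=\theta/2$, a contradiction.
\end{proof}

\subsection{Raising the height}

\begin{prop}\label{raise}
Let $Y$ be an $h$-minimal variety of dimension $d$, let $D\ne Y$ be a closed subvariety, and let $f\colon Y\to(\PP^1)^s$ be a morphism.
Assume \eqref{hyp}.
Then there is an integral closed subvariety $S\subset C(Y,f)/\mu_n$ such that
\begin{enumerate}
\item $\dim S\leq\max\big(nd-q^a/p^2,\ nd/p\big)$;
\item $S$ is not contained in the image of $C(D)\cap C(Y,f)$;
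\item $I(\tilde S)\not\subset I_{h+1}$ for a smooth projective model $\tilde S$ of $S$.
\end{enumerate}
\end{prop}

\begin{proof}
The fixed locus of $C(D)$ is $D$, and $I(D)\subset I_h$ by Lemma \ref{minimal}.
We take $N$ so large that Lemma \ref{large} holds for $T=C(D)$ and that Proposition \ref{small} holds.
The number $j:=q^a/p^2$ is an integer, and $j\leq M/2$.
Consequently,
\begin{equation}\label{less}
\ord\pi_*(t^j\xi)<M.
\end{equation}

The class $\xi$ comes from some $\xi'\in\Omega_*(C(Y,f)_N)$.
A point of $C(Y)$ with nontrivial stabilizer is fixed by $\mu_p$.
Such points form the closed subvariety $\Mor(\mu_n/\mu_p,Y)$, which has dimension $nd/p$.
We apply Lemma \ref{cut} with $r=1$ to the restriction of $\xi'$ to the part of $C(Y,f)$ where the action is free.
It shows that $t^j\xi'$ is supported on $T_N$ for an invariant closed subvariety $T\subset C(Y,f)$ of dimension at most $\max(nd-j,\,nd/p)$.

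Therefore $\pi_*(t^j\xi)$ is an integral linear combination of classes $[Z\to B_N]$, where $Z$ is smooth, connected, and projective over $T_N$.
By \eqref{less}, one of these varieties $Z$ satisfies
$$
\ord\,[Z\to B_N]<M.
$$
Let $S$ be the closure of the image of the composition $Z\to T_N\to T/\mu_n$.
It has property (1).
If (2) failed, the morphism $Z\to C(Y)_N$ would factor through $C(D)_N$, contradicting Lemma \ref{large}.

It remains to check (3).
The variety $B_N$ is open in the $\PP^1$-bundle $\bar B:=\PP(\cO\oplus\cO(-n))$ over $\PP^N$.
We choose a smooth projective compactification $\bar Z$ of $Z$ to which the morphisms $Z\to\bar B$ and $Z\to S$ extend.
Since $Z$ is proper over $B_N$, the preimage of $B_N$ in $\bar Z$ is $Z$.
So $[\bar Z\to\bar B]$ restricts to $[Z\to B_N]$.
The latter class has finite order, whence
$$
[\bar Z\to\bar B]\notin I_{h+1}\,\Omega^*(\bar B).
$$
By the projective bundle formula, $\Omega^*(\bar B)$ is a free $\LL$-module on which the pairing $(x,y)\mapsto\deg(xy)$ is perfect.
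Hence there is $y\in\Omega^*(\bar B)$ with $\deg\big([\bar Z\to\bar B]\cdot y\big)\notin I_{h+1}$.
This element belongs to $I(\bar Z)$ by the projection formula.
Finally, $\bar Z$ dominates $S$, so there is a rational map $\bar Z\dashrightarrow\tilde S$, and $I(\bar Z)\subset I(\tilde S)$ by Lemma \ref{basic}.
\end{proof}

\section{Kummer points}\label{points}

In this section we fix a power $m$ of $p$ and a projective $F$-variety $V$.
For a field $k$ over $F$ and $c_1,\dots,c_s\in k^\times$, we write
$$
k\{c_1,\dots,c_s\}:=k\big(\mu_m,\ c_1^{1/m},\dots,c_s^{1/m}\big).
$$

\begin{dfn}
The field $k$ is \emph{$s$-good} if $V$ has a point over $k\{c_1,\dots,c_s\}$ for some $c_1,\dots,c_s\in k^\times$.
\end{dfn}

An $s$-good field is $(s+1)$-good, and its extensions are $s$-good.

\begin{lemma}\label{special}
Let $Y$ be a smooth connected variety such that $F(Y)$ is $s$-good.
Then any field $k$ with $Y(k)\ne\emptyset$ is $s$-good.
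\end{lemma}

\begin{proof}
The completed local ring of $Y_k$ at a rational point is a ring of power series over $k$.
Hence $F(Y)$ embeds in an iterated Laurent series field $k((u_1))\cdots((u_d))$.
It suffices therefore to show that $k$ is $s$-good if $k((u))$ is.

Assume that $V$ has a point over $k((u))\{c_1,\dots,c_s\}$.
Up to an $m$th power, each $c_l$ is the product of a power of $u$ and some $b_l\in k^\times$.
So $V$ has a point over $k\{b_1,\dots,b_s\}((u^{1/m}))$.
Being projective, $V$ then has a point over $k\{b_1,\dots,b_s\}$.
\end{proof}

For $h\geq1$, let $d_h$ be the least dimension of a smooth projective connected variety $Y$ such that
$$
I(Y)\not\subset I_h\qquad\text{and}\qquad F(Y)\text{ is $(h-1)$-good}.
$$
We set $d_h=\infty$ if there is no such variety.

\begin{lemma}\label{dh}
Any such variety $Y$ of dimension $d_h$ is $h$-minimal.
In particular, a finite $d_h$ is divisible by $p^h-1$.
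\end{lemma}

\begin{proof}
Otherwise there is a morphism $Z\to Y$ with $Z$ smooth, projective and connected, $\dim Z<d_h$, and $[Z]\notin I_h$.
The field $F(Z)$ is $(h-1)$-good by Lemma \ref{special}.
This contradicts the definition of $d_h$.
The last statement follows from Lemma \ref{minimal}.
\end{proof}

\begin{prop}\label{step}
Let $a\geq1$ be such that $p^a$ divides $m$.
If
$$
h-1+\frac{d_h}{p^{ah}}<\frac{p^h-1}{2},
$$
then
$$
\frac{d_{h+1}}{p^{a(h+1)}}\leq\max\Big(\frac{d_h}{p^{ah}}-\frac1{p^2},\ \ \frac1p\cdot\frac{d_h}{p^{ah}}\Big).
$$
\end{prop}

\begin{proof}
Put $s:=h-1$ and $n:=p^a$.
Let $Y$ be as in Lemma \ref{dh}, and let $f_1,\dots,f_s\in F(Y)^\times$ be such that $V$ has a point over $E:=F(Y)\{f_1,\dots,f_s\}$.
After a birational modification of $Y$, the functions $f_l$ define a morphism $f\colon Y\to\Pi=(\PP^1)^s$.

Let $U\subset Y$ be a dense open subset on which all $f_l$ are regular and invertible.
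The normalization $U'$ of $U$ in $E$ is a connected component of the finite \'etale $U$-scheme given by the equations
$$
x_0^m=1,\qquad x_1^m=f_1,\quad\dots,\quad x_s^m=f_s.
$$
Shrinking $U$, we may assume that the $E$-point of $V$ extends to a morphism $U'\to V$.
Then the following holds:
\begin{equation}\label{spread}
\text{if $y\in U(k')$, then $V$ has a point over $k'\{f_1(y),\dots,f_s(y)\}$.}
\end{equation}

We apply Proposition \ref{raise} with $D:=Y\setminus U$ and get a subvariety $S\subset C(Y,f)/\mu_n$.
Let us show that the field $k:=F(S)$ is $(s+1)$-good.

The reduced fiber of $C(Y,f)$ over the generic point of $S$ is a homogeneous space under $\mu_n$.
It is thus a torsor under a quotient of $\mu_n$, which is isomorphic to $\mu_r$ for a divisor $r$ of $n$.
By Kummer theory, this torsor has a point over $k':=k\{c\}$ for some $c\in k^\times$.
Since $k'$ contains the $n$th roots of unity, such a point is a family of $n$ points $y_\zeta\in Y(k')$, indexed by these roots.

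All $y_\zeta$ have the same image in $\Pi$.
This image is rational over $k$, because the morphism $C(Y,f)\to\Pi$ is invariant and factors through $C(Y,f)/\mu_n$.
By property (2) of $S$, at least one point $y=y_\zeta$ lies in $U$.
Hence $f_1(y),\dots,f_s(y)\in k^\times$.
By \eqref{spread}, the variety $V$ has a point over
$$
k\{c,\ f_1(y),\dots,f_s(y)\}.
$$

So $F(S)$ is $h$-good, and by property (3) we have $d_{h+1}\leq\dim S$.
We finish by dividing the bound (1) by $q^a=p^{a(h+1)}$.
\end{proof}

\begin{thm}\label{kummer}
For every power $m$ of $p$ there is an integer $s$, depending only on $p$ and $m$, with the following property.
Let $F$ be a field of characteristic $0$ and let $V$ be a smooth projective $F$-variety with $\dim V<(p-1)m/2$ and $[V]\notin p\LL$.
Then there are a finite extension $k/F$ of degree prime to $p$ and elements $c_1,\dots,c_s\in k^\times$ such that $V$ has a point over $k\{c_1,\dots,c_s\}$.
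\end{thm}

\begin{proof}
We may assume that $V$ is connected.
For $a\geq0$ and $h\geq1$, we set $\gamma(a,h):=d_h/p^{ah}$ and consider the condition
$$
(*_{a,h})\qquad\qquad h-1+\gamma(a,h)<\frac{p^h-1}{2}.
$$
Write $m=p^b$.
We claim that for each $a=b,b-1,\dots,0$ there is an integer $h_a$, depending only on $p$ and $m$, such that $(*_{a,h_a})$ holds.

The field $F(V)$ is $0$-good and $[V]\notin I_1$.
Therefore $d_1\leq\dim V$, and we can take $h_b=1$.

Assume that $1\leq a\leq b$ and that $(*_{a,h})$ holds.
By Proposition \ref{step},
$$
\gamma(a,h+1)\leq\max\big(\gamma(a,h)-p^{-2},\ \gamma(a,h)/p\big)\leq\gamma(a,h).
$$
Since $p^{h+1}-p^h\geq2$, condition $(*_{a,h+1})$ holds as well.
So the displayed inequality is valid for all $h\geq h_a$.
As long as $\gamma(a,h)>1/4$, it decreases at each step by at least $\min(p^{-2},1/8)$, and its initial value is less than $p^{h_a}$.
Hence there is an integer $h\geq4$, depending only on $p$ and $h_a$, with $\gamma(a,h)\leq1/4$.
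For this $h$ we have
$$
h-1+\gamma(a-1,h)=h-1+p^h\gamma(a,h)\leq h-1+\frac{p^h}{4}<\frac{p^h-1}{2}.
$$
We take $h_{a-1}:=h$, and the claim is proved.

For $h=h_0$, condition $(*_{0,h})$ gives $d_h<p^h-1$.
By Lemma \ref{dh}, $d_h=0$.
This means that there is an $(h-1)$-good finite extension $k/F$ with $I(\Spec k)\not\subset I_h$.
The ideal $I(\Spec k)$ is generated by $[k:F]$, so this degree is prime to $p$.
The theorem holds with $s=h_0-1$.
\end{proof}

If $F$ is $p$-special, then $k=F$, and we obtain Theorem \ref{intro1}.

\begin{example}\label{exponent}
Let $F$ be the union of the fields $\C((x^{1/l}))((y^{1/l}))$ over all $l$ prime to $p$.
This field is $p$-special.
For a power $m$ of $p$, all the fields $F\{c_1,\dots,c_s\}$ are contained in $F':=F(x^{1/m},y^{1/m})$.
Let $V$ be the Weil transfer to $F$ of the Severi--Brauer variety of the degree $p$ symbol algebra $(x^{1/m},y^{1/m})$ over $F'$.
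Then $\chi(V,\cO_V)=1$ and $\dim V=(p-1)m^2$.
The algebra is not split, so $V(F')=\emptyset$.
Thus the exponent in Theorem \ref{intro1} has to grow at least as the square root of the dimension.
\end{example}

\section{The radical closure of a $p$-special field}\label{closure}

In this section $F$ is $p$-special and $K:=F^{\rad}$.
The field $K$ is $p$-special as well.
So the index of a nonempty $K$-variety is a power of $p$, and it equals $1$ only if the variety has a rational point.

\subsection{The index}

We keep the assumption that $\Char F=0$.

\begin{lemma}\label{devissage}
Let $X$ be a complete $K$-variety, and let $\cF$ be a coherent sheaf on $X$ with $\chi(X,\cF)$ not divisible by $p^j$.
Then there is a morphism $Z\to X$, with $Z$ smooth, projective and connected, such that $\chi(Z,\cO_Z)$ is not divisible by $p^j$.
\end{lemma}

\begin{proof}
By Chow's lemma and resolution of singularities, each integral closed subvariety of $X$ is the birational image of a smooth projective connected variety under a morphism $\rho\colon Z\to X$.
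By induction on the dimension of the support, the classes $\sum(-1)^i[R^i\rho_*\cO_Z]$ generate the Grothendieck group of coherent sheaves on $X$.
The Euler characteristic of such a class is $\chi(Z,\cO_Z)$.
\end{proof}

\begin{prop}\label{primetop}
A complete $K$-variety $X$ carrying a coherent sheaf with Euler characteristic prime to $p$ has a rational point.
\end{prop}

\begin{proof}
By Lemma \ref{devissage}, we may assume that $X$ is smooth and projective and that $\chi:=\chi(X,\cO_X)$ is prime to $p$.
Write $X=X'_K$, where $X'$ is a variety over a finite subextension $F'/F$ of $K/F$.
Let $V$ be the Weil transfer of $X'$ to $F$.
Over an algebraic closure, $V$ is the product of the conjugates of $X'$.
So $\chi(V,\cO_V)=\chi^{[F':F]}$ is prime to $p$.
This integer is the value of the Todd genus $\LL\to\Z$ on $[V]$, whence $[V]\notin p\LL$.

By Theorem \ref{intro1}, the set $V(K)=X'(F'\otimes_FK)$ is nonempty.
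The multiplication map $F'\otimes_FK\to K$ now yields a point in $X'(K)=X(K)$.
\end{proof}

\begin{thm}\label{index}
For any nonempty complete $K$-variety $X$, the index of $X$ is the greatest common divisor of the Euler characteristics of the coherent sheaves on $X$.
\end{thm}

\begin{proof}
The degree of a closed point is the Euler characteristic of its structure sheaf.
So we only need to show that $\ind X$ divides $\chi(X,\cF)$ for any $\cF$.
Assume that it does not.
By Lemma \ref{devissage}, there is a morphism $Z\to X$ with $Z$ smooth and projective such that $\chi:=\chi(Z,\cO_Z)$ is not divisible by $\ind X$.
Let $r<\ind X$ be the highest power of $p$ dividing $\chi$.

The cohomology of the structure sheaf of $\Sym^rZ$ is the $r$th graded symmetric power of $H^*(Z,\cO_Z)$.
Hence
$$
\chi(\Sym^rZ,\cO)=\binom{\chi+r-1}{r}=\frac{\chi}{r}\cdot\prod_{i=1}^{r-1}\frac{\chi+i}{i}.
$$
Each factor on the right is a $p$-adic unit.
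By Proposition \ref{primetop}, the variety $\Sym^rZ$ has a rational point.
This point is an effective $0$-cycle of degree $r$ on $Z$.
Its push-forward to $X$ shows that $\ind X$ divides $r$, a contradiction.
\end{proof}

\begin{cor}\label{rc}
Any smooth complete rationally connected $K$-variety has a rational point.
\end{cor}

\begin{proof}
For such a variety $X$ we have $H^i(X,\cO_X)=0$ for $i>0$, by \cite[IV.3.8]{Ko} and Hodge symmetry.
So $\chi(X,\cO_X)=1$.
\end{proof}

Theorem \ref{intro2} is proved.
The next statement shows that no variety over $K$ has the two properties of norm varieties recalled at the beginning of the paper.

\begin{cor}
The class in $\LL$ of a smooth projective connected $K$-variety $X$ is divisible by $\ind X$.
\end{cor}

\begin{proof}
The $K$-theory characteristic numbers of $X$ are Euler characteristics of virtual vector bundles, so they are divisible by $\ind X$.
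By the Hattori--Stong theorem \cite{Hat}, \cite{St}, these numbers embed each homogeneous component of $\LL$ as a direct summand in a free abelian group.
\end{proof}

\subsection{Forms, Galois groups and torsors}

In this subsection the characteristic is only assumed to be different from $p$.

\begin{cor}\label{C1}
The field $K$ is $C_1$: any form over $K$ of positive degree $e$ in more than $e$ variables has a nontrivial zero.
\end{cor}

\begin{proof}
A projective hypersurface $X$ defined by such a form satisfies $\chi(X,\cO_X)=1$, whether it is smooth or not.
In characteristic $0$ we conclude by Proposition \ref{primetop}.

Let $\Char F=l>0$.
Since $l\ne p$ and $F$ is $p$-special, $F$ is perfect.
Let $F_0$ be the field of fractions of the ring of Witt vectors of $F$, and let $F_1$ be the fixed field of a Sylow pro-$p$ subgroup of the absolute Galois group of $F_0$.
The field $F_1$ is $p$-special and Henselian, and the finite subextensions of $F_1/F_0$ have degree prime to $p$.
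So the residue field of $F_1$ is $F$.
Moreover, modulo any power of $p$, the value group of $F_1$ is generated by the value of $l$, which is not divisible by $p$.

It follows that $F_1^{\rad}$ is obtained from $F_1$ in two steps.
Adjoining the $p$-power roots of all units gives an unramified extension with residue field $K$.
Adjoining then the $p$-power roots of $l$ gives a totally ramified extension.
Thus $K$ is the residue field of $F_1^{\rad}$.
We lift the given form to the valuation ring of $F_1^{\rad}$, take a zero whose coordinates generate the unit ideal, and reduce it.
\end{proof}

A $C_1$-field has cohomological dimension at most $1$, and a pro-$p$ group of cohomological dimension at most $1$ is free (see \cite[II.3.2 and I.4.2]{Se}).
Hence the absolute Galois group of $K$ is a free pro-$p$ group.
In particular, we have the statement conjectured in \cite{Bo}:

\begin{cor}\label{free}
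Let $k$ be a field of characteristic $\ne p$ containing all $p$-power roots of unity, and let $P$ be a Sylow pro-$p$ subgroup of its absolute Galois group.
Then the closed commutator subgroup of $P$ is a free pro-$p$ group.
\end{cor}

\begin{proof}
Let $F$ be the perfect closure of the fixed field of $P$.
It is $p$-special.
By Kummer theory, the closed commutator subgroup of $P$ is the absolute Galois group of $F^{\rad}$.
\end{proof}

\begin{cor}\label{torsors}
Any torsor under a smooth connected linear algebraic group over a $p$-special field $F$ of characteristic $\ne p$ is split by a finite subextension of $F^{\rad}/F$.
If $F$ contains all $p$-power roots of unity, this extension is abelian.
\end{cor}

\begin{proof}
The field $K$ is perfect and $C_1$.
By Steinberg's theorem \cite[III.2.3]{Se}, the torsor is trivial over $K$, and so over a finite subextension.
\end{proof}

\appendix
\renewcommand{\thesection}{LT}

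\section{Quotients of Lubin--Tate groups}\label{LT}

Let $h,a\geq1$, $n=p^a$, $q=p^{h+1}$ and $W=W(\F_q)$.
We write $\val$ for the valuation of an algebraic closure of $W[1/p]$ with $\val p=1$.
The \emph{points} of a formal group law are the elements of positive valuation.

By \cite{LT}, there is a formal group law $G$ over $W$ with $[p]_G(x)=px+x^q$.
Multiplication by $p$ is surjective on the points of $G$, and its kernel $G[p]$ has order $q$.
A point of exact order $p^j$, where $j\geq1$, is a root of an Eisenstein polynomial over $W$ of degree $q^{j-1}(q-1)$.
Its valuation is therefore
\begin{equation}\label{torsion}
\frac{1}{q^{j-1}(q-1)}.
\end{equation}

We fix a point $\varpi$ of order $n$.
Then $\cO:=W[\varpi]$ is a complete discrete valuation ring with uniformizer $\varpi$.
Let $\Gamma$ be the cyclic group of order $n$ generated by $\varpi$, and let
$$
g(x):=\prod_{c\in\Gamma}(x+_Gc)=g_1x+g_2x^2+\cdots\in\cO[[x]].
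$$
By a theorem of J.~Lubin \cite[Theorem 1.4]{Lu}, there is a formal group law $G'$ over $\cO$ such that $g$ is a homomorphism $G\to G'$.
Let $\varphi'\colon\LL\to\cO$ be the homomorphism classifying $G'$.
We set
$$
\theta:=\frac{(p-1)p^h}{q-1}\qquad\text{and}\qquad\kappa:=\frac{\theta}{p^h-1}.
$$

\begin{prop}\label{valuations}
We have:
\begin{enumerate}
\item $\val\varphi'(v_h)=\theta p^{-ah}$;
\item $\val\varphi'(x)\geq\theta$ for all $x\in I_h$;
\item $0\leq\val g_1\leq\kappa$ and $\val(g_2/g_1)\geq-\kappa$.
\end{enumerate}
\end{prop}

\begin{proof}
The series $g$ has Weierstrass degree $n$, and its kernel on points is $\Gamma$.
The relation $[p]_{G'}\circ g=g\circ[p]_G$ shows that $[p]_{G'}$ has Weierstrass degree $q$.
It also shows that $[p]_{G'}$ vanishes at the $q$ distinct points $g(x)$, where $x$ runs over the group $[p]_G^{-1}(\Gamma)/\Gamma$.
By the Weierstrass preparation theorem, $[p]_{G'}$ is the product of an invertible series over $\cO$ and the monic polynomial $Q$ with these $q$ roots.

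There is an exact sequence
$$
0\to(G[p]+\Gamma)/\Gamma\to[p]_G^{-1}(\Gamma)/\Gamma\xrightarrow{\ [p]_G\ }\Gamma/[p]_G\Gamma\to0,
$$
in which the outer groups have orders $p^h$ and $p$.
Accordingly, the nonzero roots of $Q$ are of two kinds.

There are $p^h-1$ roots $g(x)$ with $x\in G[p]\setminus\Gamma$.
For such $x$, the product $g(x)=\prod(x+_Gc)$ has $p$ factors of order $p$.
By \eqref{torsion}, these roots have valuation at least
$$
\alpha:=\frac{p}{q-1}.
$$
For the other $q-p^h$ roots $g(x)$, the point $[p]_G(x)$ generates $\Gamma$.
Then all $n$ factors $x+_Gc$ have order $p^{a+1}$, and the valuation of the root is
$$
\beta:=\frac{p^a}{q^a(q-1)}<\alpha.
$$

Up to sign, the coefficient of $x^i$ in $Q$ is the sum of all products of $q-i$ distinct roots.
For $i=p^h$, exactly one product has the least valuation, namely the product of the roots of the second kind.
So this coefficient has valuation
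$$
(q-p^h)\beta=\theta p^{-ah}.
$$
For $i<p^h$, the valuation of the coefficient is at least $\theta p^{-ah}+(p^h-i)\alpha$.
Both statements remain true after multiplying $Q$ by an invertible series, so they hold for $[p]_{G'}$.
The first one is (1).
The ideal $I_h$ is generated by coefficients of $[p](x)$ of degrees $i\leq p^{h-1}$, and $(p^h-p^{h-1})\alpha=\theta$.
This proves (2).

The element $g_1$ is the product of the nonzero points of $\Gamma$.
By \eqref{torsion},
$$
\val g_1=\sum_{j=1}^a\frac{p^j-p^{j-1}}{q^{j-1}(q-1)}=\frac{p-1}{q-1}\sum_{j=0}^{a-1}p^{-hj}<\frac{p-1}{q-1}\cdot\frac{p^h}{p^h-1}=\kappa.
$$
Finally, write $x+_Gc=c+u_cx+\cdots$ with $u_c\in\cO$.
Then $g_2/g_1=\sum_{c\ne0}u_c/c$, and so
$$
\val(g_2/g_1)\geq-\frac{1}{q-1}\geq-\kappa.\qedhere
$$
\end{proof}

\begin{thebibliography}{99}

\bibitem{An}
M.~Ando,
\emph{Isogenies of formal group laws and power operations in the cohomology theories $E_n$},
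Duke Math. J. \textbf{79} (1995), 423--485.

\bibitem{six}
T.~Barthel, M.~Hausmann, N.~Naumann, T.~Nikolaus, J.~Noel, N.~Stapleton,
\emph{The Balmer spectrum of the equivariant homotopy category of a finite abelian group},
Invent. Math. \textbf{216} (2019), 215--240.

\bibitem{Bo}
F.~A. Bogomolov,
\emph{On the structure of Galois groups of the fields of rational functions},
Proc. Sympos. Pure Math. \textbf{58}, Part 2, Amer. Math. Soc., 1995, 83--88.

\bibitem{CGR}
V.~Chernousov, P.~Gille, Z.~Reichstein,
\emph{Resolving $G$-torsors by abelian base extensions},
J. Algebra \textbf{296} (2006), 561--581.

\bibitem{CTM}
J.-L. Colliot-Th\'el\`ene, D.~Madore,
\emph{Surfaces de del Pezzo sans point rationnel sur un corps de dimension cohomologique un},
J. Inst. Math. Jussieu \textbf{3} (2004), 1--16.

\bibitem{tD}
T.~tom Dieck,
\emph{Bordism of $G$-manifolds and integrality theorems},
Topology \textbf{9} (1970), 345--358.

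\bibitem{ELW}
H.~Esnault, M.~Levine, O.~Wittenberg,
\emph{Index of varieties over Henselian fields and Euler characteristics of coherent sheaves},
J. Algebraic Geom. \textbf{24} (2015), 693--718.

\bibitem{Hat}
A.~Hattori,
\emph{Integral characteristic numbers for weakly almost complex manifolds},
Topology \textbf{5} (1966), 259--280.

\bibitem{Ha}
O.~Haution,
\emph{Fixed point theorems involving numerical invariants},
Compos. Math. \textbf{155} (2019), 260--288.

\bibitem{KM}
N.~A. Karpenko, A.~S. Merkurjev,
\emph{On standard norm varieties},
Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{46} (2013), 175--214.

\bibitem{Ko}
J.~Koll\'ar,
\emph{Rational curves on algebraic varieties},
Springer, 1996.

\bibitem{La}
P.~S. Landweber,
\emph{Annihilator ideals and primitive elements in complex bordism},
Illinois J. Math. \textbf{17} (1973), 273--284.

\bibitem{LM}
M.~Levine, F.~Morel,
\emph{Algebraic cobordism},
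Springer, 2007.

\bibitem{Lu}
J.~Lubin,
\emph{Finite subgroups and isogenies of one-parameter formal Lie groups},
Ann. of Math. (2) \textbf{85} (1967), 296--302.

\bibitem{LT}
J.~Lubin, J.~Tate,
\emph{Formal complex multiplication in local fields},
Ann. of Math. (2) \textbf{81} (1965), 380--387.

\bibitem{MS}
A.~S. Merkurjev, A.~A. Suslin,
\emph{$K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism},
Izv. Akad. Nauk SSSR Ser. Mat. \textbf{46} (1982), 1011--1046.

\bibitem{Po}
L.~Positselski,
\emph{Koszul property and Bogomolov's conjecture},
Int. Math. Res. Not. (2005), no.~31, 1901--1936.

\bibitem{QW}
C.~Quadrelli, T.~S. Weigel,
\emph{Oriented pro-$\ell$ groups with the Bogomolov--Positselski property},
Res. Number Theory \textbf{8} (2022), Paper No.~21.

\bibitem{Se}
J.-P. Serre,
\emph{Galois cohomology},
Springer, 1997.

\bibitem{St}
R.~E. Stong,
\emph{Relations among characteristic numbers. I},
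Topology \textbf{4} (1965), 267--281.

\bibitem{SJ}
A.~Suslin, S.~Joukhovitski,
\emph{Norm varieties},
J. Pure Appl. Algebra \textbf{206} (2006), 245--276.

\bibitem{Vi}
A.~Vishik,
\emph{Symmetric operations for all primes and Steenrod operations in algebraic cobordism},
Compos. Math. \textbf{152} (2016), 1052--1070.

\bibitem{Vo}
V.~Voevodsky,
\emph{On motivic cohomology with $\mathbf{Z}/l$-coefficients},
Ann. of Math. (2) \textbf{174} (2011), 401--438.

\bibitem{Wi}
O.~Wittenberg,
\emph{Sur une conjecture de Kato et Kuzumaki concernant les hypersurfaces de Fano},
Duke Math. J. \textbf{164} (2015), 2185--2211.

\end{thebibliography}

\end{document}
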